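\documentclass[11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks=true]{hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{ex}[thm]{Example}
\newtheorem*{ques*}{Question}
\numberwithin{equation}{section}
\newcommand{\bbR}{\mathbb{R}}
\newcommand{\bbH}{\mathbb{H}}
\newcommand{\bbP}{\mathbb{P}}
\newcommand{\bbE}{\mathbb{E}}
\newcommand{\calD}{\mathcal{D}}
\newcommand{\calG}{\mathcal{G}}
\newcommand{\calM}{\mathcal{M}}
\newcommand{\calN}{\mathcal{N}}
\newcommand{\calO}{\mathcal{O}}
\newcommand{\calP}{\mathcal{P}}
\newcommand{\calQ}{\mathcal{Q}}
\newcommand{\calS}{\mathcal{S}}
\newcommand{\dimB}{\overline{\dim}_B}
\newcommand{\dpr}{\delta_{\mathrm{pr}}}
\newcommand{\dnp}{\delta_{\mathrm{np}}}
\DeclareMathOperator{\Isom}{Isom}
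\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\PGL}{PGL}

\title[Slices of limit sets and geodesic submanifolds]{Entropy rigidity, slices of limit sets, and totally geodesic submanifolds of infinite-volume hyperbolic manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Given a convex cocompact hyperbolic manifold, we determine the largest dimension in which its limit set can meet the boundary of a totally geodesic plane, or any $C^1$ submanifold of the same dimension.
The answer is the value predicted by transversality, unless a proper geodesic subspace has a large stabilizer.
This proves an analogue for Kleinian groups of Furstenberg's slicing conjecture, with no hypothesis on the ends or on arithmetic.
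The main step is a rigidity theorem for measures invariant under the frame flow alone.
The same method gives an analogue of Furstenberg's intersection conjecture for pairs of Fuchsian groups.
\end{abstract}

\maketitle

\section{Introduction}

Recent work of Miller \cite{Miller} classifies the $\SO_0(m,1)$-invariant Radon measures on the planes through the interior of the core of a convex cocompact hyperbolic manifold with Fuchsian ends, and proves an arithmeticity theorem for such manifolds.
Together with the orbit closure theorems of McMullen--Mohammadi--Oh \cite{MMO,MMOcore} and Lee--Oh \cite{LO}, this carries into infinite volume a principle established by Ratner \cite{Ratner} for lattices: \emph{every} geodesic plane behaves like a typical one, unless there is an algebraic obstruction.
All of these results restrict the ends of the manifold, and necessarily so.
For general convex cocompact manifolds, the closure of a plane can be a fractal \cite[App~A]{MMO} and the arithmeticity theorem fails \cite[Thm~1.6]{Miller}.
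One would like to know which form of the principle survives.

Let $\Gamma<G=\Isom(\bbH^n)$ be nonelementary and convex cocompact, with limit set $\Lambda$ and critical exponent $\delta=\dim\Lambda$.
If a geodesic plane is bounded by the $k$-sphere $S$, then $S\cap\Lambda$ consists of the endpoints of the rays in the plane that stay bounded in $\Gamma\backslash\bbH^n$.
Its dimension measures how often the plane returns to the convex core.
For almost every $S$ this dimension is at most $\max\{0,\delta-(n-1-k)\}$ \cite[Ch~10]{Mattila}.
The same threshold governs the ergodicity of unipotent flows \cite{MO,MS,Dufloux}.
A plane with a large stabilizer can of course exceed this value.

\begin{ques*}
If a geodesic plane meets the limit set in more than the typical dimension, must the excess be accounted for by the stabilizer of a proper geodesic subspace?
\end{ques*}

We show that the answer is yes, in every dimension and codimension.
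Write $\Gamma_F$ for the stabilizer of a round sphere $F\subseteq S^{n-1}$ and $\delta(\Gamma_F)$ for its critical exponent, and put
$$\alpha_k(\Gamma)=\sup_F\bigl(\delta(\Gamma_F)-\max\{0,\dim F-k\}\bigr),$$
where $F$ ranges over the round spheres of positive dimension.
The choice $F=S^{n-1}$ gives the typical value $\delta-(n-1-k)$, and circles show that $\alpha_k(\Gamma)\ge0$.

\begin{thm}\label{thm:slice}
Let $1\le k\le n-2$ and let $\Gamma<\Isom(\bbH^n)$ be nonelementary and convex cocompact.
Then every compact $k$-dimensional $C^1$ submanifold $\Sigma\subset S^{n-1}$ satisfies
$$\dimB(\Sigma\cap\Lambda)\le\alpha_k(\Gamma).$$
Moreover, $\alpha_k(\Gamma)$ equals the supremum of $\dim_H(S\cap\Lambda)$ over all round $k$-spheres $S$.
\end{thm}

Here $\dimB$ and $\dim_H$ denote upper box and Hausdorff dimension.
In dimension three we obtain the following statement, whose hypothesis holds for almost every Schottky group and almost every quasi-Fuchsian group (see Example~\ref{ex:generic}).

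\begin{cor}\label{cor:three}
Let $n=3$ and suppose that no nonelementary subgroup of $\Gamma$ preserves a circle.
Then every circle, and every compact $C^1$ arc, meets $\Lambda$ in a set of upper box dimension at most $\max\{0,\delta-1\}$.
\end{cor}

The estimate behind Theorem~\ref{thm:slice} is uniform, so it also controls all unipotent orbits at once.
We write $N=\{n_y\mid y\in\bbR^{n-1}\}$ for the unstable horospherical subgroup of $G$.

\begin{cor}\label{cor:returns}
In the setting of Theorem~\ref{thm:slice}, let $U\subset\bbR^{n-1}$ be a $k$-dimensional subspace, let $\Omega\subset\Gamma\backslash G$ be compact, and let $\epsilon>0$.
There is a constant $C$ such that, for all $x\in\Omega$ and $T\ge1$,
$$\vol\{u\in U\mid |u|\le T,\ xn_u\in\Omega\}\le CT^{\alpha_k(\Gamma)+\epsilon}.$$
\end{cor}

The proof of Theorem~\ref{thm:slice} has three steps.
\begin{enumerate}
\item Showing that entropy of the frame flow along a plane forces entropy transverse to it,
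\item Showing that a measure with no transverse entropy lives on one geodesic submanifold, and
\item Building an invariant measure from a large slice.
\end{enumerate}
The measure in the last step is invariant only under the frame flow, which has far too many invariant measures to classify.
The first two steps show that these measures are nevertheless constrained.

To state the result, regard $g\in G$ as a M\"obius transformation of $\bbR^{n-1}\cup\{\infty\}$, and write $\widehat E=E\cup\{\infty\}$ for a subspace $E\subseteq\bbR^{n-1}$.
Given an ergodic invariant measure and a subspace $U\subseteq\bbR^{n-1}$, let $h_U$ be the entropy contribution of $U$, that is, the dimension of the conditional measures along the orbits of $\{n_u\mid u\in U\}$.

\begin{thm}\label{thm:entropy}
Let $\Gamma<G$ be any discrete subgroup.
Let $m$ be a compactly supported probability measure on $\Gamma\backslash G$ which is invariant and ergodic under the frame flow and has entropy $h>0$.
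Then there are a subspace $E\subseteq\bbR^{n-1}$ and a round sphere $F$ such that $g\widehat E\in\Gamma F$ for $m$-almost every $\Gamma g$ and $h\le\delta(\Gamma_F)$.
Moreover, for every subspace $U\subseteq\bbR^{n-1}$, either $h_U=0$ or
$$h\ge h_U+\dim E-\dim(E\cap U).$$
\end{thm}

When $n=3$ and $U$ is a line, this says that a measure with $h_U>0$ either lives on the frames tangent to a single plane with nonelementary fundamental group, or satisfies $h\ge h_U+1$.
We are not aware of an earlier result of this kind even for closed manifolds.

Statements like Theorem~\ref{thm:slice} go back to Furstenberg \cite{Furstenberg}, who conjectured the corresponding bound for slices of the product of a $\times2$-invariant set and a $\times3$-invariant set.
His conjecture was proved by Shmerkin \cite{Shmerkin} and by Wu \cite{Wu}.
In their setting, magnification moves the slope of a slice by an irrational rotation, so that the slopes equidistribute.
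In our setting the analogous property would be invariance of $m$ under rotations of the frame, and then Marstrand's theorems apply, as in the work of Dufloux \cite{Dufloux} on the Bowen--Margulis--Sullivan measure.
A measure built from an exceptional slice has no reason to be invariant in this way, and we use the nonlinearity of M\"obius maps instead.
Projection theorems without exceptional directions are known for many linear and nonlinear conformal fractals \cite{HS,BKPW}, but these control only typical fibers.

A manifold with Fuchsian ends has round spheres in its limit set, so Theorem~\ref{thm:slice} gives only the trivial bound there.
In dimension three we can do better by isolating the properly immersed planes.
Let $\dpr$ be the supremum of $\delta(\Gamma_C)$ over the circles $C$ whose orbit $\Gamma C$ is closed, and let $\dnp$ be the supremum over all other circles.
If $\Gamma C$ is closed, then $C\cap\Lambda$ is simply the limit set of $\Gamma_C$.

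\begin{thm}\label{thm:proper}
Let $\Gamma<\Isom(\bbH^3)$ be nonelementary and convex cocompact, and put
$$\beta_0=\max\{\delta-1,\ \dnp,\ \tfrac12\dpr\}.$$
If $\Gamma C$ is not closed, then $\dimB(C\cap\Lambda)\le\beta_0$.
Moreover, for each $\epsilon>0$, only finitely many closed orbits $\Gamma C$ have $\delta(\Gamma_C)>\beta_0+\epsilon$.
\end{thm}

The factor $\frac12$ is optimal.
By \cite[Thm~1.1]{Miller}, the arithmetic hypothesis in the next statement holds whenever infinitely many properly immersed planes meet the core.

\begin{cor}\label{cor:fuchsianends}
Suppose that an infinite-volume convex cocompact hyperbolic $3$-manifold with Fuchsian ends covers an arithmetic manifold.
Then the supremum of $\dimB(C\cap\Lambda)$ over the circles with nonclosed orbit is exactly $\max\{\delta-1,\frac12\}$.
\end{cor}

We do not know whether the term $\frac12$ can be dropped for Hausdorff dimension, and we do not treat manifolds with cusps.
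Finally, the same proof gives the counterpart of Furstenberg's conjecture in its original form, as a statement about intersections.

\begin{thm}\label{thm:pairs}
Let $\Gamma_1,\Gamma_2<\PGL_2(\bbR)$ be nonelementary and convex cocompact, with limit sets $\Lambda_i$ and critical exponents $\delta_i$.
For every $C^1$ diffeomorphism $f$ of the circle,
$$\dimB(\Lambda_1\cap f\Lambda_2)\le\max\Bigl\{\delta_1+\delta_2-1,\ \sup_{c\in\PGL_2(\bbR)}\delta(\Gamma_1\cap c\Gamma_2c^{-1})\Bigr\}.$$
In particular, the bound is $\max\{0,\delta_1+\delta_2-1\}$ when the two length spectra are disjoint.
\end{thm}

\medskip\noindent\textbf{Outline of the proofs.}
We describe the argument for $n=3$.
A frame determines a circle through its forward endpoint.
In Section~\ref{sec:shear}, we magnify the unstable conditional measure at this endpoint by the factor $2^j$ along the circle and by the factor $4^j$ across it.
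In the limit we see a product measure.
An entropy comparison shows that, at most scales, the same picture is obtained by magnifying one fixed measure on the sphere.
Now take a second frame on the same stable leaf.
Its circle is tangent to the first, and the two magnifications differ by a shear $(u,v)\mapsto(u,v+\kappa u^2)$, where $\kappa$ records the difference of the curvatures.
If $\kappa\ne0$ and $h_U>0$, a product measure can remain a product under this shear only if its second factor is smooth.
This gives $h\ge h_U+1$.

In Section~\ref{sec:carrier} we treat the case where the two circles always agree.
The distribution of the circle then has dimension zero, and we show that it must be atomic.
Section~\ref{sec:slices} passes from slices to measures.
Section~\ref{sec:proper} proves Theorem~\ref{thm:proper}, the idea being that an orbit which visits a properly immersed plane gains entropy only during the half of the visit in which it moves away.
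Sections~\ref{sec:pairs} and \ref{sec:examples} contain Theorem~\ref{thm:pairs} and the examples.

Several ideas here come from elsewhere.
The use of a shear goes back to Ratner's $H$-property \cite{RatnerH} and the low-entropy method \cite{Lindenstrauss}, and the use of product structures to Einsiedler--Katok \cite{EK}.
Rigidity through comparison of magnified measures appears in work of Hochman \cite{Hochman}.
The closest precedent is \cite[\S5]{Miller}, where a sublinear entropy difference between two descriptions of a plane yields translation invariance.
There the two descriptions come from compact boundary components, whereas ours come from two frames with the same future.
The construction of the equivariant field in Section~\ref{sec:carrier} is adapted from \cite[Prop~5.5]{Miller}, and the weight in Section~\ref{sec:proper} is a Margulis function as in \cite{EMM,MOIsolation}.

\section{Background}\label{sec:background}

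Put $d=n-1$ and identify $G$ with the M\"obius group of $S^d=\bbR^d\cup\{\infty\}$.
All logarithms are in base $2$.
Define
$$a_t(y)=2^{-t}y,\qquad n_b(y)=y+b,\qquad w(y)=y/|y|^2,\qquad n_b^-=wn_bw,$$
and let $A$, $N$, $N^-$ be the corresponding subgroups.
Then $n_ba_t=a_tn_{2^tb}$ and
\begin{equation}\label{eqn:taylor}
n_b^-(y)=y+|y|^2b-2\langle b,y\rangle y+O(|y|^3).
\end{equation}
Right translation by $a_t$ on $X=\Gamma\backslash G$ is the frame flow at speed $\ln2$, so the entropy of $a_1$ in base $2$ is the usual entropy of the flow.
The endpoints of $g$ are $g^+=g(0)$ and $g^-=g(\infty)$.
The cosets $gN$ and $gN^-$ are the unstable and stable leaves, and $g^+$ is constant on the latter.
Right translation by $w$ reverses time and exchanges the two kinds of leaves.

A round sphere $F$ is the set of null lines in a Lorentzian subspace of $\bbR^{n,1}$, which we denote by $V_F$.
Affine subspaces of $\bbR^d$, together with $\infty$, count as round spheres.

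\subsection{Convex cocompact groups}\label{sec:cc}

The conical limit set of a discrete group $\Delta$ has Hausdorff dimension at most $\delta(\Delta)$, with equality if $\Delta$ is nonelementary \cite{BJ,Paulin}.
Suppose that $\Gamma$ is convex cocompact.
Its elementary subgroups have exponent zero.
Its limit set is Ahlfors regular \cite{Sullivan}, so a ball of radius $r$ contains at most $C(r/r')^\delta$ points of $\Lambda$ that are $r'$-separated, for $r'\le r$.
A geodesic ray from a bounded set to a point of $\Lambda$ stays within bounded distance of the convex hull.
Hence, for compact $K_0\subset X$, the set
\begin{equation}\label{eqn:compact}
\{\Gamma ga_t\mid \Gamma g\in K_0,\ g^+\in\Lambda,\ t\ge0\}
\end{equation}
is relatively compact.
If an orbit $\Gamma F$ is closed, then it is discrete and the plane bounded by $F$ is properly immersed.
In that case $\Gamma_F$ is convex cocompact with limit set $F\cap\Lambda$.

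\subsection{Leafwise measures}\label{sec:leafwise}

Let $\Gamma$ be any discrete group, let $m$ be a compactly supported $A$-invariant probability on $X$, and let $\widetilde m$ be its lift to $G$.
Disintegrating $\widetilde m$ along the cosets of $N$, of $N^-$, and of $\{n_u\mid u\in U\}$ gives Radon measures $\nu_g$ and $\nu_g^-$ on $\bbR^d$ and $\nu_g^U$ on $U$.
We use the following standard facts \cite[\S6--7]{EL}.

These measures are defined up to scalars, depend only on $\Gamma g$, and have $0$ in their supports.
On a conull set,
\begin{equation}\label{eqn:covariance}
\nu_{ga_t}\propto(2^t)_*\nu_g,\qquad \nu_{gn_y}\propto(n_{-y})_*\nu_g,
\end{equation}
and similarly for $\nu^U$.
The measures $\nu^U$ are the conditional measures of $\nu_g$ along the translates of $U$.
The local dimension
$$h_U(g)=\lim_{r\to0}\frac{\log\nu_g^U(B(0,r))}{\log r}\le\dim U$$
exists almost everywhere and is $A$-invariant.
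Passing to almost every ergodic component of $m$ does not change the leafwise measures.
If $m$ is ergodic with entropy $h$, then $\nu_g$ and $\nu_g^-$ both have local dimension $h$, and $h_U\le h$.

From here through Section~\ref{sec:carrier}, we assume that $m$ is ergodic and $h>0$.

\begin{lemma}\label{lem:span}
There is a nonzero subspace $E^+\subseteq\bbR^d$ such that, for almost every $g$, the measure $\nu_g$ is carried by $E^+$ and gives zero mass to all points and all proper round subspheres of $\widehat{E^+}$.
The same holds for $\nu_g^-$ with a subspace $E^-$.
\end{lemma}

\begin{proof}
The span of $\supp\nu_g$ is $A$-invariant, so it is a constant $E^+$, which is nonzero since $h>0$.
The probability that $\supp\nu_g\cap B(0,r)$ spans $E^+$ is independent of $r$ by Equation~\eqref{eqn:covariance} and tends to $1$ as $r\to\infty$, so it equals $1$.
Therefore the function
$$\omega(g)=\min_{E'}\frac1{\nu_g(B(0,1))}\int_{B(0,1)}\dist(y,E')\,d\nu_g(y),$$
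where $E'$ ranges over the proper subspaces of $E^+$, is positive almost everywhere.

Suppose that the lemma fails.
By the density theorem and Equation~\eqref{eqn:covariance}, for a positive measure set of $g$ there is a point or proper subsphere which has $\nu_g$-density one at $0$.
Under magnification it converges to its tangent space, so $\omega(ga_t)\to0$ as $t\to\infty$.
This contradicts Poincar\'e recurrence.
The assertion for $\nu^-$ follows by reversing time.
\end{proof}

\subsection{The endpoint measure}\label{sec:endpoint}

A \emph{box} is a small open set $\calO=\{zn_y\mid z\in Z,\ |y|<r_0\}\subset G$ of positive $\widetilde m$-measure, where $Z$ is a transversal to the cosets of $N$.
The images of finitely many boxes cover $\supp m$.
Let $m_\calO$ be the normalized restriction of $\widetilde m$ to $\calO$.
For $g=zn_y$ with law $m_\calO$, let $\nu_z$ be the conditional law of $y$ given $z$.
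It is a translated restriction of $\nu_g$.

Let $\overline\nu$ be the average of the law of $g^+$ and the round probability measure on $S^d$.
Let $\xi_j$ be the dyadic cube of side $2^{-j}$ containing $g^+$ in a fixed chart.
We write $H$ for Shannon entropy and $I$ for mutual information.
The next lemma is a version of \cite[Thm~2.4]{Kaimanovich}.

\begin{lemma}\label{lem:endpoint}
We have $I(z;\xi_j)=o(j)$.
Moreover, for each $\epsilon>0$, the inequalities
$$\overline\nu(B(g^+,r))\ge r^{h+\epsilon},\qquad \nu_z(B(y,r))\le r^{h-\epsilon}$$
hold with $m_\calO$-probability tending to $1$ as $r\to0$.
\end{lemma}

\begin{proof}
Since $\nu_z$ has local dimension $h$, we have the second inequality and $H(\xi_j\mid z)\ge hj-o(j)$.

Partition $\supp m$ into finitely many sets of small diameter.
The ergodic components of $m$ for $a_1$ all have entropy $h$.
By the Shannon--McMillan--Breiman theorem, a set of measure $1-o(1)$ is covered by $2^{(h+\epsilon/2)j}$ cylinders of length $j$.
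Two points of $\calO$ in the same cylinder remain close in $G$ until time $j$, so their forward endpoints are $O(2^{-j})$ apart.
Thus $\xi_j$ takes one of $O(2^{(h+\epsilon/2)j})$ values with probability $1-o(1)$.
Discarding the values of exceptionally small probability gives the first inequality.
Since $\epsilon$ is arbitrary, we also get $H(\xi_j)\le hj+o(j)$.
\end{proof}

\section{Entropy transverse to a geodesic plane}\label{sec:shear}

Fix a subspace $U\subseteq\bbR^d$, put $V=U^\perp$, and let $V_0$ be the orthogonal projection of $E^-$ to $V$.
This section is devoted to the following inequality.

\begin{prop}\label{prop:shear}
If $h_U>0$, then $h\ge h_U+\dim V_0$.
\end{prop}

Write points of $\bbR^d$ as $(u,v)\in U\times V$ and put $\Delta_j(u,v)=(2^ju,4^jv)$.
Fix $\phi(u,v)=\phi_U(u)\phi_V(v)$, where each factor is continuous, compactly supported, radially nonincreasing, and equal to $1$ near $0$.
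Let $\calM$ be the space of Radon measures $\lambda$ on $\bbR^d$ with $\lambda(\phi)=1$, in the weak-$*$ topology.
Define $\lambda_j(g)\in\calM$ by
$$\lambda_j(g)\propto(\Delta_j)_*\nu_g.$$
Throughout this section, $j$ is uniformly distributed in $\{1,\ldots,J\}$ and independent of $g$, and limits are taken as $J\to\infty$.

\subsection{Product structure of the magnified measures}

\begin{lemma}\label{lem:product}
Let $\Gamma g$ have law $m$.
The laws of $\lambda_j(g)$ are tight, and every subsequential limit in law $\lambda$ has the following properties.
\begin{enumerate}
\item[(i)] Almost surely $\lambda=\lambda^U\otimes\lambda^V$, where $\lambda^U$ has local dimension $h_U$ at $0$.
\item[(ii)] For every integer $l\ge1$, we have $\bbE\bigl[-\log\lambda(\phi(2^l\cdot))\bigr]\le lh$.
\end{enumerate}
\end{lemma}

\begin{proof}
Decomposing $\bbR^d$ into cubes of diameter less than $r$ shows that any probability $\nu$ satisfies
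$$\int\frac{\nu(B(y,R))}{\nu(B(y,r))}\,d\nu(y)\le C(R/r)^d,\qquad r\le R.$$
Apply this to $(\Delta_j)_*\nu_z$ in each box of a finite cover.
For each $R$, the masses $\lambda_j(g)(B(0,R))$ are therefore bounded in probability, which is tightness.

For (i), let $\lambda'_j(g)\in\calM$ be the normalized image of $\nu_g$ under $(u,v)\mapsto(u,2^jv)$.
Then $\lambda_j(g)=\lambda_j'(ga_j)$, so $\lambda_j(g)$ and $\lambda_j'(g)$ have the same law.
Normalize $\nu_g^U$ by $\nu_g^U(\phi_U)=1$.
On a large cube, write $\nu_g=\int\rho_v\otimes\delta_v\,d\tau(v)$, where the $\rho_v$ are probabilities on $U$.
By Lebesgue differentiation, for almost every $g$ the origin is a Lebesgue point of $v\mapsto\rho_v$ with respect to $\tau$, and $\rho_0$ is proportional to the restriction of $\nu_g^U$.
Together with tightness, this gives
$$\lambda_j'(g)(\psi\otimes\chi)-\nu_g^U(\psi)\,\lambda_j'(g)(\phi_U\otimes\chi)\longrightarrow0$$
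in probability for all $\psi\in C_c(U)$ and $\chi\in C_c(V)$.
Taking a limit in law of the pair $(\lambda_j'(g),\nu_g^U)$, we see that $\lambda$ is a product whose first factor has the law of $\nu_g^U$.

For (ii), fix $j$ and put $f(g)=-\log\lambda_j(g)(\phi(2^l\cdot))\ge0$.
By Equation~\eqref{eqn:covariance},
$$\sum_{i=0}^{p-1}f(ga_{il})=\log\frac{\nu_g(\phi\circ\Delta_j)}{\nu_g(\phi\circ2^{pl}\Delta_j)}=plh+o(p)$$
almost everywhere.
The ergodic theorem gives $\int f\,dm=lh$ for every $j$, and (ii) follows from Fatou's lemma.
\end{proof}

\subsection{Comparison with the endpoint measure}

Fix a box $\calO$ and define $\overline\lambda_j(g)\in\calM$ by
$$\overline\lambda_j(g)\propto(\Delta_jg^{-1})_*\overline\nu.$$
In contrast to $\lambda_j(g)$, these measures are all obtained from a single measure on the sphere.

\begin{lemma}\label{lem:compare}
Let $g$ have law $m_\calO$.
Then $\lambda_j(g)(\psi)-\overline\lambda_j(g)(\psi)\to0$ in probability for every $\psi\in C_c(\bbR^d)$.
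\end{lemma}

\begin{proof}
Write $g=zn_y$ and $\overline\nu_z=(z^{-1})_*\overline\nu$.
We must compare the magnifications of $\nu_z$ and $\overline\nu_z$ at $y$.
Let $\calQ_i$, for $i\ge0$, be the nested partitions of $\bbR^d$ into products of dyadic cubes of side $2^{-i}$ in $U$ and side $4^{-i}$ in $V$.
Translate all of them by one independent vector, uniformly distributed in the unit cube.
The position of $y$ in its cell $\calQ_i(y)$ is then uniform for every $i$.
Put
$$L_i=\log\frac{\nu_z(\calQ_i(y))}{\overline\nu_z(\calQ_i(y))}.$$
The expectation $\bbE L_i$ is an average of relative entropies, so it is nonnegative and nondecreasing in $i$.

We claim that $\bbE L_i=o(i)$.
Fix $\epsilon>0$ and put $r=4^{-i}/i$.
Given $z$ and the partitions, let $\calG$ be the set of $y$ for which
$$B(y,r)\subset\calQ_i(y),\qquad \nu_z(B(y,2r))\le r^{-3\epsilon}\,\overline\nu_z(B(y,r)).$$
By Lemma~\ref{lem:endpoint}, we have $y\in\calG$ with probability tending to $1$.
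For a cell $Q\in\calQ_i$, summing over a maximal $2r$-separated subset of $\calG\cap Q$ gives $\nu_z(\calG\cap Q)\le r^{-3\epsilon}\overline\nu_z(Q)$.
The cells with $\nu_z(\calG\cap Q)<\nu_z(Q)/2$ have total mass at most $2\nu_z(\calG^c)$.
Hence $L_i\le7\epsilon i$ with probability tending to $1$.
Also $L_i\le C(i+1)$ everywhere, because $\overline\nu$ dominates half of the round measure.
This proves the claim.

By the chain rule, $\bbE L_{i+p}-\bbE L_i$ is the expected relative entropy between the distributions that $\nu_z$ and $\overline\nu_z$, conditioned on $\calQ_i(y)$, induce on $\calQ_{i+p}$.
For fixed $p$, the sum of these differences over $i\le J$ is $o(J)$.
By Pinsker's inequality, when $i$ is uniform in $\{0,\ldots,J\}$, the total variation distance between the two distributions tends to zero in probability.

It remains to pass from cells to test functions.
Let $\epsilon>0$, and let $\phi_j,\psi_j$ be the compositions of $\phi,\psi$ with $y'\mapsto\Delta_j(y'-y)$.
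Choose $l$ so that $\calQ_{j-l}(y)$ contains both supports with probability at least $1-\epsilon$.
By tightness there is $c>0$ such that, with probability at least $1-2\epsilon$ for large $J$, the function $\phi_j$ has $\nu_z$-average at least $c$ on this cell.
Choose $p$ so that $\phi_j$ and $\psi_j$ oscillate by less than $\epsilon c^2$ on the cells of $\calQ_{j-l+p}$.
By the preceding paragraph, the ratios $\nu_z(\psi_j)/\nu_z(\phi_j)$ and $\overline\nu_z(\psi_j)/\overline\nu_z(\phi_j)$ differ by $O(\epsilon)$ with probability $1-O(\epsilon)$ for large $J$.
With probability tending to $1$, these ratios are $\lambda_j(g)(\psi)$ and $\overline\lambda_j(g)(\psi)$.
\end{proof}

\subsection{Translation invariance of the transverse factor}

\begin{proof}[Proof of Proposition~\ref{prop:shear}]
Fix a box $\calO$ and let $g$ have law $m_\calO$.
Given $g$, choose $g_i=gn^-_{b_i}$ for $1\le i\le d$ independently from the conditional measure of $m_\calO$ on $gN^-$.
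Each $g_i$ has law $m_\calO$, and the vectors $b_i$ almost surely span $E^-$ by Lemma~\ref{lem:span}.
Their projections $\kappa_i$ to $V$ therefore span $V_0$.

Since the image of $m_\calO$ in $X$ is bounded by a multiple of $m$, we may pass to a subsequence along which
$$\bigl(\lambda_j(g),\lambda_j(g_1),\ldots,\lambda_j(g_d),b_1,\ldots,b_d\bigr)$$
converges in law, say to $(\lambda,\lambda^1,\ldots,\lambda^d,b_1,\ldots,b_d)$.
By Lemma~\ref{lem:product}, the measures $\lambda,\lambda^1,\ldots,\lambda^d$ are almost surely products as in part (i), and by part (ii) their supports contain $0$.

By definition, $\overline\lambda_j(g_i)$ is proportional to the image of $\overline\lambda_j(g)$ under $\Delta_jn^-_{-b_i}\Delta_j^{-1}$.
By Equation~\eqref{eqn:taylor}, these maps converge locally uniformly, together with their inverses, to the shear
\begin{equation}\label{eqn:shear}
\sigma_i(u,v)=(u,v-|u|^2\kappa_i).
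\end{equation}
Applying Lemma~\ref{lem:compare} to both $g$ and $g_i$ gives $\lambda^i\propto(\sigma_i)_*\lambda$ almost surely.

Disintegrate this identity over $U$.
Since $\lambda$ and $\lambda^i$ are both products, the translates of $\lambda^V$ by $-|u|^2\kappa_i$ are proportional to one another for $\lambda^U$-almost every $u$, and hence for every $u\in\supp\lambda^U$ by continuity.
Since $\lambda^U$ has local dimension $h_U\in(0,\infty)$ at $0$, the origin is a nonisolated point of this support.
Thus the closed group of translations which preserve $\lambda^V$ up to a scalar contains $s\kappa_i$ for arbitrarily small $s>0$.
It therefore contains each line $\bbR\kappa_i$, and so it contains $V_0$.
The scalars depend continuously on the translation.
Packing disjoint $V_0$-translates of a small ball into the unit ball, we obtain
\begin{equation}\label{eqn:frostman}
\lambda^V(B(0,r))=O(r^{\dim V_0}).
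\end{equation}

Now $m$ is bounded by the sum of the images of finitely many measures $m_\calO$.
Along a common subsequence, Equation~\eqref{eqn:frostman} therefore holds almost surely for the limit in Lemma~\ref{lem:product} as well.
For that limit,
$$\liminf_{l\to\infty}-\frac1l\log\lambda(\phi(2^l\cdot))\ge h_U+\dim V_0$$
almost surely.
Lemma~\ref{lem:product}(ii) and Fatou's lemma complete the proof.
\end{proof}

\section{The geodesic carrier of an invariant measure}\label{sec:carrier}

In this section we prove Theorem~\ref{thm:entropy}.
First apply Proposition~\ref{prop:shear} with $U=E^+$.
Then $h_U=h$, so $V_0=0$ and $E^-\subseteq E^+$.
Reversing time gives the opposite inclusion.
We therefore put
$$E=E^+=E^-,\qquad F(g)=g\widehat E.$$
The sphere $F(g)$ is constant along the flow and almost everywhere constant along stable and unstable leaves.
Let $\calS$ be the manifold of round spheres of dimension $\dim E$.

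\begin{prop}\label{prop:atomic}
There is a sphere $F\in\calS$ such that $F(g)\in\Gamma F$ for almost every $g$.
\end{prop}

\begin{proof}
We may assume that $E\ne\bbR^d$.
Fix a box $\calO$, let $g=zn_y$ have law $m_\calO$, and let $\eta$ be the law of $F(g)$.
If $\eta$ has an atom, we are done by ergodicity, so suppose that it has none.
The sphere $F(g)$ is almost surely a function of the unstable plaque, and also of the stable plaque.
Lemma~\ref{lem:span} therefore gives the following.
\begin{enumerate}
\item[$(*)$] Conditioned on $F(g)=F$, neither $g^+$ nor $g^-$ lies with positive probability in a given finite set or proper subsphere of $F$.
\end{enumerate}

We first show that $\eta$ has dimension zero.
Given $F=F(g)$, take $p=\dim E+2$ conditionally independent copies of $g^+$, with dyadic cubes $\xi^1_j,\ldots,\xi_j^p$.
By $(*)$, the corresponding null lines almost surely span $V_F$, and their span is a locally Lipschitz function of them.
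If $F_j$ denotes the dyadic cube of $F$ in a chart of $\calS$, it follows that $H(F_j\mid\xi_j^1,\ldots,\xi_j^p)=o(j)$.
Conditional independence and Lemma~\ref{lem:endpoint} now give
$$H(F_j)\le I(F;\xi_j^1,\ldots,\xi_j^p)+o(j)\le p\,I(F;\xi_j)+o(j)\le p\,I(z;\xi_j)+o(j)=o(j).$$

Let $\overline\eta=\sum_\gamma c_\gamma\gamma_*\eta$, with positive weights of sum $1$.
This measure is non-atomic and $\Gamma$-quasi-invariant.
By ergodicity, the preimage of an $\overline\eta$-null set under $g\mapsto F(g)$ is $\widetilde m$-null.
Fix a Riemannian metric on $\calS$.
The entropy bound shows that $j^{-1}\log\overline\eta(B(F,2^{-j}))\to0$ in $\overline\eta$-probability.
By telescoping, for each fixed $l$,
\begin{equation}\label{eqn:flat}
\frac1J\sum_{j=1}^J\log\frac{\overline\eta(B(F,2^{-j+l}))}{\overline\eta(B(F,2^{-j-l}))}\longrightarrow0
\end{equation}
in $\overline\eta$-probability.

We next construct an equivariant field of probabilities.
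If $F'\ne F$ is close to $F$, then $V_{F'}$ is the graph of a nonzero map $\Theta\in\Hom(V_F,V_F^\perp)$, and the assignment $(F,F')\mapsto[\Theta]$ is $G$-equivariant.
For large $j$, let $\zeta_{F,j}$ be the law of $[\Theta]$ when $F'$ is drawn from the normalized restriction of $\overline\eta$ to $B(F,2^{-j})$.
For the remaining $j$, choose any probability measurably.

Fix $\gamma\in\Gamma$.
The set $\gamma^{-1}B(\gamma F,2^{-j})$ lies between the balls $B(F,2^{-j\pm l})$, with $l$ locally bounded in $F$.
Moreover, almost every $F$ is a Lebesgue point of the positive density $d(\gamma^{-1})_*\overline\eta/d\overline\eta$.
Equation~\eqref{eqn:flat} therefore gives
$$\frac1J\sum_{j=1}^J\int\|\zeta_{\gamma F,j}-\gamma_*\zeta_{F,j}\|_{\mathrm{TV}}\,d\overline\eta(F)\longrightarrow0.$$
The projective fibers are compact, so the fields $J^{-1}\sum_{j\le J}\zeta_{F,j}$ have a weak-$*$ limit point $\zeta_F$.
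It satisfies $\zeta_{\gamma F}=\gamma_*\zeta_F$ almost everywhere.

Finally, consider the probability $(g^{-1})_*\zeta_{F(g)}$ on $\bbP\Hom(V_{\widehat E},V_{\widehat E}^\perp)$.
It depends only on $\Gamma g$ and is $A$-equivariant, so its $m$-average is $A$-invariant.
Since $A$ acts diagonalizably with positive eigenvalues, Poincar\'e recurrence shows that this average is carried by eigenlines.
The group $A$ acts trivially on $V_{\widehat E}^\perp$ and with different weights on the null lines $0$ and $\infty$, so every eigenvector vanishes on one of these two lines.
Thus, for almost every $g$ and $\zeta_{F(g)}$-almost every $[\Theta]$, either $g^+$ or $g^-$ lies in $\ker\Theta$.
However, for fixed $F$ and $\Theta\ne0$, the kernel meets $F$ in a finite set or a proper subsphere.
This contradicts $(*)$ by Fubini's theorem.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:entropy}]
Take $E$ and $F$ as above.
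The last assertion is Proposition~\ref{prop:shear}, since $\dim V_0=\dim E-\dim(E\cap U)$.
To bound $h$, choose a box $\calO$ in which $\calO_F=\{g\in\calO\mid F(g)=F\}$ has positive measure.
For almost every $g\in\calO_F$, there are $t_i\to\infty$ and $\gamma_i\in\Gamma$ with $ga_{t_i}\in\gamma_i\calO_F$.
Since $F(ga_t)=F$, each $\gamma_i$ lies in $\Gamma_F$, and hence $g^+$ is a conical limit point of $\Gamma_F$.
A set of positive $\nu_z$-measure has Hausdorff dimension at least $h$, so $h\le\delta(\Gamma_F)$.
\end{proof}

\section{From slices to invariant measures}\label{sec:slices}

From now on $\Gamma$ is convex cocompact and $U$ is a $k$-dimensional subspace.
We follow the usual proof of the variational principle, arranged so that it can be refined in the next section.

Call a finite set $S\subset U\cap B(0,1)$ \emph{$(g,J)$-admissible} if it is $2^{-J}$-separated and lies within $2^{-J}$ of $g^{-1}\Lambda$.
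Let $m_S$ be the law of $\Gamma gn_ua_t$, where $u\in S$ and $t\in[0,J]$ are uniform and independent.
If $\Gamma g$ ranges over a compact set $K_0$, then by Equation~\eqref{eqn:compact} all these measures are carried by one compact set $K$.
Every limit of such measures with $J\to\infty$ is $A$-invariant.

Let $K'\subseteq K$ and $l\ge1$.
We call $f:K'\to\bbR$ an \emph{$l$-code with constant $C$} if, for every $x\in X$,
$$\sum_D\ \sup\{2^{-f(xn_u)}\mid u\in D,\ xn_u\in K'\}\le C,$$
where $D$ ranges over the dyadic cubes in $U$ of side $2^{-l}$ that meet $B(0,2\sqrt d)$, and an empty supremum is zero.

\begin{lemma}\label{lem:gibbs}
Let $f$ be an $l$-code on $K'$ with constant $C$, and let $S$ be $(g,J)$-admissible with $m_S$ carried by $K'$.
Then
$$\frac lJ\log|S|\le\int f\,dm_S+\log C+O(1+l^2/J),$$
where the implied constant depends only on $d$.
\end{lemma}

\begin{proof}
Let $\calD_j$ be the dyadic partition of $U$ of side $2^{-j}$, and compute entropies for the uniform measure on $S$.
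Fix $t\in[j,j+1]$ and a point $u_0$ in a cube of $\calD_j$.
On this cube $gn_ua_t=gn_{u_0}a_tn_{2^t(u-u_0)}$.
The map $u\mapsto2^t(u-u_0)$ sends the cube into $B(0,2\sqrt d)$ and sends the cubes of $\calD_{j+l}$ to cubes of side comparable to $2^{-l}$.
Jensen's inequality therefore gives
$$H(\calD_{j+l}\mid\calD_j)\le\frac1{|S|}\sum_{u\in S}f(\Gamma gn_ua_t)+\log C+O(1).$$
Average over $t\in[0,J]$, using $\sum_{j<J}H(\calD_{j+l}\mid\calD_j)=l\log|S|+O(l^2)$.
\end{proof}

\begin{lemma}\label{lem:code}
Let $m$ be an $A$-invariant probability on $K$.
There is a constant $C$ such that, for every $\epsilon>0$ and all large $l$, there is a bounded nonnegative $l$-code $f$ on $K$ with constant $C$ which is continuous $m$-almost everywhere and satisfies $\int|f/l-h_U|\,dm<\epsilon$.
\end{lemma}

\begin{proof}
Cover $K$ by finitely many open charts $Z\times D_0$, with coordinates $(z,u)\mapsto zn_u$, where $D_0\subset U$ is a cube and $Z$ is a transversal.
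In each chart, cut $D_0$ by a grid of side $2^{-l}$ and cut $Z$ into finitely many small pieces.
We may arrange that all boundaries are $m$-null.
On a cell $Z'\times D$, take the value
$$\min\Bigl\{kl,\ -\log\frac{m(Z'\times D)}{m(Z'\times D_0)}\Bigr\},$$
which we interpret as $kl$ if $m(Z'\times D)=0$.
Let $f(x)$ be the minimum of these values over the charts containing $x$.

Along one plaque $\{z\}\times D_0$, the displayed ratios sum to at most $1$ and there are $O(2^{kl})$ cells.
A bounded piece of a $U$-orbit meets boundedly many plaques.
Hence $f$ is an $l$-code whose constant depends only on the charts.
As the partitions of the transversals are refined, the ratios converge almost everywhere to the conditional masses of the cubes $D$, by the martingale theorem.
As $l\to\infty$, the logarithms of these masses divided by $-l$ converge in measure to the local dimension $h_U\le k$.
Bounded convergence finishes the proof.
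\end{proof}

\begin{prop}\label{prop:uniform}
Let $K_0\subset X$ be compact, and let $\calN(J)$ be the largest size of a $(g,J)$-admissible set with $\Gamma g\in K_0$.
Then $\limsup_{J\to\infty}J^{-1}\log\calN(J)\le\alpha_k(\Gamma)$.
\end{prop}

\begin{proof}
Choose admissible sets $S_i$ realizing the upper limit $\beta$ and such that $m_{S_i}\to m$.
Lemmas~\ref{lem:gibbs} and \ref{lem:code} give $\beta\le\int h_U\,dm+\epsilon+O(1/l)$, and hence $\beta\le\int h_U\,dm$.
By Theorem~\ref{thm:entropy}, each ergodic component of $m$ has either $h_U=0$ or
$$h_U\le\delta(\Gamma_F)-\bigl(\dim E-\dim(E\cap U)\bigr)\le\delta(\Gamma_F)-\max\{0,\dim F-k\}.$$
In both cases $h_U\le\alpha_k(\Gamma)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:slice}]
For $\xi\in\Sigma\cap\Lambda$, choose an isometry $\theta$ of the round sphere with $\theta(0)=\xi$ and $\theta\widehat U$ tangent to $\Sigma$ at $\xi$.
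By Equation~\eqref{eqn:compact}, all the frames $g=\theta a_s$ with $s\ge0$ project into one compact set $K_0$.
Fix $J$.
Since $\Sigma$ is compact and $C^1$, the set $g^{-1}\Sigma\cap B(0,1)$ lies within $2^{-J}$ of $U$ for all large $s$, uniformly in $\xi$.
Hence the part of $\Sigma\cap\Lambda$ in any sufficiently small ball $B(\xi,r)$ is covered by $C\calN(J)$ balls of radius $2^{-J}r$ centered on $\Sigma\cap\Lambda$, where $C$ depends only on $d$.
Iterating gives $\dimB(\Sigma\cap\Lambda)\le J^{-1}\log(C\calN(J))$, and Proposition~\ref{prop:uniform} gives the upper bound.

For the last assertion, fix $F$.
By Section~\ref{sec:cc}, we have $\dim_H(F\cap\Lambda)\ge\delta(\Gamma_F)$.
If $\dim F\le k$, take any $k$-sphere containing $F$.
If $0<\dim F-k<s<\delta(\Gamma_F)$, apply the Marstrand--Mattila slicing theorem \cite[Thm~10.10]{Mattila} inside $F$ to a subset of $F\cap\Lambda$ of positive finite $s$-dimensional measure.
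It gives a $k$-sphere meeting $\Lambda$ in dimension at least $s-(\dim F-k)$.
\end{proof}

Corollary~\ref{cor:three} is the case $n=3$, $k=1$.

\begin{proof}[Proof of Corollary~\ref{cor:returns}]
For $\Gamma g\in\Omega$, the set $g^{-1}\Lambda$ contains a point of bounded norm.
Hence, if $x=\Gamma g$ and $xn_u$ both lie in $\Omega$, then $u$ is within a constant $C_1$ of $g^{-1}\Lambda$.
We may assume that $T=2^t$ is large and that there is such a $u$ with $T/2\le|u|\le T$.
Then $(ga_{-t})^{-1}\Lambda$ contains two bounded points at a definite distance from each other, so $xa_{-t}$ lies in a fixed compact set.
Apply Proposition~\ref{prop:uniform} to $ga_{-t}$ with $2^{-J}$ comparable to $C_1/T$.
\end{proof}

\section{Isolating the properly immersed planes}\label{sec:proper}

In this section $n=3$, so we identify $\bbR^2$ with $\mathbb C$ and take $U=\bbR$.
For a circle $C$ with closed orbit, the set
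$$\calP_C=\{\Gamma g\mid g\widehat U\in\Gamma C\}$$
is a closed submanifold of $X$ invariant under $A$ and the elements $n_u$.
Let $\calP$ be a finite union of such sets, for circles with $\Gamma_C$ nonelementary.
Put $s=\dpr/2$ and $\rho(x)=-\log\dist(x,\calP)$, using a left-invariant metric on $G$.
With $K$ as in Section~\ref{sec:slices}, put
$$K'=\{\Gamma g\in K\smallsetminus\calP\mid g^+\in\Lambda\}.$$

\begin{lemma}\label{lem:margulis}
There is a constant $C$ such that, for every $l\ge1$ and all sufficiently large $L$, the function
$$f'(x)=sl+\log l+s\bigl(\rho(x)-\rho(xa_l)\bigr)$$
is an $l$-code on $K'\cap\{\rho>L\}$ with constant $C$.
\end{lemma}

\begin{proof}
The Lie algebra of $G$ consists of the complex quadratic vector fields on $\mathbb C$, and the real ones generate the stabilizer of $\widehat U$.
We need only consider base points $x$ close to $\calP$.
Write $x=\Gamma p\exp(iq)$, where $\Gamma p\in\calP$ and $q$ is a small real polynomial of degree at most $2$.
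Conjugation by $n_ua_l$ carries $q$ to $q_u(y)=2^lq(u+2^{-l}y)$.
Let $u$ be bounded with $xn_u\in K'$.
The points $xn_ua_l$ lie in a compact set independent of $l$, by Equation~\eqref{eqn:compact}.
Thus, once $L$ is large,
$$\dist(xn_u,\calP)\asymp\|q\|,\qquad \dist(xn_ua_l,\calP)\asymp\|q_u\|,$$
with constants independent of $l$.
Let $r(u)$ be the minimum of $1$ and the distance from $u$ to the complex roots of $q$.
Since $|q(u)|\ge c\,r(u)^2\|q\|$ and $\|q_u\|\ge c\,2^{-l}\|q\|$, we obtain
$$\|q_u\|\ge c\,2^l\max\{r(u),2^{-l}\}^2\,\|q\|.$$

By compactness, if $L$ is large then all of these $u$ lie within $2^{-l}$ of $U\cap p^{-1}\Lambda$.
The latter set is the image of the limit set of one of finitely many convex cocompact groups, each of exponent at most $2s$.
Hence, for $r\ge2^{-l}$, at most $C(2^lr)^{2s}$ cubes of side $2^{-l}$ contain such a $u$ with $r(u)\le r$.
Summing over $r=2^{-i}$ for $0\le i\le l$ gives
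$$\sum_D\sup_{u\in D}2^{s(\rho(xn_ua_l)-\rho(xn_u))}\le C\sum_r(2^lr)^{2s}(2^lr^2)^{-s}\le Cl\,2^{sl},$$
as required.
\end{proof}

\begin{prop}\label{prop:isolation}
Let $\Gamma g_i$ lie in a compact set and let $S_i\subset g_i^{-1}\Lambda$ be $(g_i,J_i)$-admissible with $J_i\to\infty$.
Suppose that $J_i^{-1}\log\dist(\Gamma g_i,\calP_C)\to0$ for every circle $C$ with closed orbit and nonelementary stabilizer.
Then $\limsup J_i^{-1}\log|S_i|\le\beta_0$.
\end{prop}

\begin{proof}
Pass to a subsequence with $J_i^{-1}\log|S_i|\to\beta$ and $m_i=m_{S_i}\to m$.
Consider an ergodic component of $m$ with $h_U>0$.
Then $U\subseteq E$ in Theorem~\ref{thm:entropy}.
Either $E=\bbR^2$ and $h_U\le\delta-1$, or $E=U$ and $h_U\le\delta(\Gamma_F)$.
Thus $h_U\le\beta_0$ almost everywhere outside the union of the sets $\calP_C$ with $\Gamma_C$ nonelementary.
There are only countably many of these, since $C$ is determined by two elements of $\Gamma$.
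Given $\epsilon>0$, we can therefore choose a finite union $\calP$ with
$$\int_{X\smallsetminus\calP}h_U\,dm\le\beta_0\,m(X\smallsetminus\calP)+\epsilon.$$
If $\calP$ can be taken empty, we are done as in Proposition~\ref{prop:uniform}.

Take $l$ large and $f$ as in Lemma~\ref{lem:code}, and then take $L$ large with $m(\rho=L)=0$.
The function equal to $f$ on $\{\rho\le L\}$ and to $f'$ on $\{\rho>L\}$ is an $l$-code on $K'$ with constant independent of $l$ and $L$.
The measures $m_i$ are carried by $K'$ for large $i$, so Lemma~\ref{lem:gibbs} gives
$$l\beta\le\int_{\rho\le L}f\,dm+(sl+\log l)\,m(\rho>L)+s\limsup_i\int_{\rho>L}(\rho-\rho\circ a_l)\,dm_i+O(1).$$

To estimate the last integral, put $\rho_L=\max\{\rho,L\}$.
Right translation by $a_t$ and by bounded $n_u$ preserves $\calP$ and changes $\rho$ by $O(1+t)$.
Telescoping along the flow, we get
$$\int(\rho_L-\rho_L\circ a_l)\,dm_i\le\frac l{J_i}\bigl(\rho_L(\Gamma g_i)+O(l)\bigr)\longrightarrow0.$$
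The integrands in the last two displays differ by $O(l)$, and only on a set of the form $\{|\rho-L|\le Cl\}$.
The $m$-measure of this set tends to zero as $L\to\infty$.
Letting $L\to\infty$ and using $s\le\beta_0$, we conclude that
$$l\beta\le\int_{X\smallsetminus\calP}f\,dm+(sl+\log l)\,m(\calP)+O(1)\le l(\beta_0+2\epsilon)+\log l+O(1).$$
Now let $l\to\infty$ and $\epsilon\to0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:proper}]
If $\Gamma C$ is not closed, cover $C$ by finitely many arcs $g((-1,1))$ with $g\widehat U=C$.
Each $\Gamma g$ has positive distance from each of the closed sets $\calP_{C'}$.
Proposition~\ref{prop:isolation} with $g_i=g$ gives $\dimB(C\cap\Lambda)\le\beta_0$.

Suppose next that $\Gamma C_i$ are distinct closed orbits with $\delta(\Gamma_{C_i})>\beta_0+\epsilon$.
Choose $g_i$ with $g_i\widehat U=C_i$ and $g_i^\pm\in\Lambda$, so that the frames $\Gamma g_i$ lie in a compact set.
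Each $\calP_C$ has positive distance from all but at most one of them.
By a diagonal choice, we may take $J_i$ so large that the hypothesis of Proposition~\ref{prop:isolation} holds and $g_i^{-1}\Lambda$ contains a $(g_i,J_i)$-admissible set of size at least $2^{(\beta_0+\epsilon)J_i}$.
This is a contradiction.
\end{proof}

\section{Intersections of Fuchsian limit sets}\label{sec:pairs}

\begin{proof}[Proof of Theorem~\ref{thm:pairs}]
Let $G=\PGL_2(\bbR)^2$ act on the torus $S^1\times S^1$, with dense chart $\bbR^2$, and put $\Gamma=\Gamma_1\times\Gamma_2$ and $\Lambda=\Lambda_1\times\Lambda_2$.
Keep the definitions of $a_t$, $n_b$, $n_b^-$, and $g^\pm$, now with $w(y)=(1/y_1,1/y_2)$.
Let $U$ be the diagonal and use the coordinates $u=y_2$ and $v=y_1-y_2$.
The $G$-translates of the closure $\widehat U$ are the graphs of M\"obius maps.

The groups $N$ and $N^-$ are still the full unstable and stable groups, and $A$ acts on them by homotheties.
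The endpoint $g^+$ is still constant on stable leaves and a local coordinate on unstable leaves, and the set in Equation~\eqref{eqn:compact} is still relatively compact.
Nothing else was used in Section~\ref{sec:leafwise} or in Lemmas~\ref{lem:endpoint}, \ref{lem:product}, \ref{lem:compare}, \ref{lem:gibbs}, and \ref{lem:code}, provided that subspheres are replaced by affine subspaces in Lemma~\ref{lem:span}.
Let $m$ be ergodic and compactly supported with $h_U>0$.

The coordinates of $n_b^-(y)$ are $y_i-b_iy_i^2+O(y_i^3)$, so the shear in Equation~\eqref{eqn:shear} becomes $(u,v)\mapsto(u,v+(b_1-b_2)u^2)$.
If $E^-\not\subset U$, the proof of Proposition~\ref{prop:shear} therefore gives $h\ge h_U+1$.
Forward endpoints of recurrent points lie in $\Lambda$, so $h\le\dim_H\Lambda\le\delta_1+\delta_2$ and $h_U\le\delta_1+\delta_2-1$.

If $E^-=U$, then the same inequality for the time-reversed measure forces $E^+=U$.
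The torus is the set of null lines of the determinant form on $2\times2$ matrices.
A graph $F$ is cut out by a nondegenerate three-dimensional subspace $V_F$, which is spanned by any three points of $F$.
A nonzero map in $\Hom(V_F,V_F^\perp)$ vanishes at no more than two points of $F$, and $A$ has the same weights as before.
The proof of Proposition~\ref{prop:atomic} thus shows that $g\widehat U$ almost surely lies in the $\Gamma$-orbit of the graph of a single map $c$.
As in the proof of Theorem~\ref{thm:entropy}, recurrence gives $h_U\le\delta(\Gamma_1\cap c\Gamma_2c^{-1})$.

The proof of Proposition~\ref{prop:uniform} now bounds the growth rate of $\calN(J)$ by the stated maximum.
Finally, let $\Sigma=\{(f(y),y)\}$.
Since $|f'|$ is bounded above and below, at each point of $\Sigma\cap\Lambda$ there is a frame $\theta$ based at that point, in a fixed compact subset of $G$, with $\theta\widehat U$ tangent to $\Sigma$.
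The covering argument in the proof of Theorem~\ref{thm:slice} then bounds $\dimB(\Sigma\cap\Lambda)$, and $\Sigma\cap\Lambda$ projects onto $\Lambda_1\cap f\Lambda_2$.
\end{proof}

\section{Examples and sharpness}\label{sec:examples}

\begin{ex}[Groups satisfying Corollary~\ref{cor:three}]\label{ex:generic}
Consider the space of Schottky groups of a fixed rank at least two, or the quasi-Fuchsian space of a closed surface.
For each nontrivial group element, the square of the trace is a nonconstant holomorphic function on this space, so it is real only on a null set.
A nonelementary group preserving a circle contains nontrivial elements with real trace.
Thus Corollary~\ref{cor:three} applies outside a countable union of null sets.
For example, almost every Schottky limit set of dimension at most $1$ meets every $C^1$ arc in dimension zero.
\end{ex}

\begin{proof}[Proof of Corollary~\ref{cor:fuchsianends}]
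In an arithmetic Kleinian lattice, the stabilizer of a circle is a Fuchsian lattice as soon as it is nonelementary \cite[\S9.5]{MR}, and the orbit of the circle is then discrete.
Hence $\dnp=0$.
The boundary planes of the core give $\dpr=1$, so Theorem~\ref{thm:proper} gives the upper bound.

For the lower bound, if $0<s<\delta-1$ then Marstrand's theorem gives uncountably many lines meeting $\Lambda$ in dimension at least $s$.
Only countably many of them have closed orbits, since such lines have nonelementary stabilizers.

It remains to realize the value $\frac12$.
The complement of $\Lambda$ is a union of round disks whose boundary planes are a definite distance apart.
Normalize one of them to be the lower half-plane.
Then any other disk which comes within $\epsilon$ of the real line has diameter $O(\epsilon)$.
Let $C$ be a circle in the closed upper half-plane tangent to the real line.
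Its orbit accumulates on that line under the cocompact stabilizer of the half-plane, so it is not closed.
An arc of $C$ of length comparable to $\sqrt\epsilon$ lies within $\epsilon$ of the real line, and each of its subarcs which avoids $\Lambda$ lies in a single disk and so has length $O(\epsilon)$.
Thus $C\cap\Lambda$ contains at least $c\,\epsilon^{-1/2}$ points that are $\epsilon$-separated, and $\dimB(C\cap\Lambda)\ge\frac12$.
\end{proof}

\end{document}
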